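# All genus-zero invariants of non-abelian linear GIT quotients, and semisimplicity of their quantum cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal X=[V^{ss}/G]$ be a Deligne–Mumford GIT quotient of a vector space by a connected reductive group. Sultani and Webb found an explicit specialization of the $J$-function of $\mathcal X$ that sees the fundamental classes of the Weyl-invariant sectors. We give an explicit specialization that sees all of Chen–Ruan cohomology and determines the whole genus-zero theory. For proper $\mathcal X$ we deduce quantum Kirwan surjectivity and prove that the big quantum cohomology is generically semisimple.

## 1. Introduction

Let $G$ be a connected complex reductive group, $V$ a representation of $G$, and $\theta$ a character. Throughout we assume:

**(H)** The $\theta$-semistable locus $V^{ss}$ is nonempty and its points have finite stabilizers.

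We call $\mathcal X=[V^{ss}/G]$ a *linear GIT quotient* and write $H=H^*(I\mathcal X;\mathbb C)$ for its Chen–Ruan cohomology.

### 1.1. Previous results

*Abelian $G$.* Here the genus-zero theory is known completely [CCK, CCIT15, CCIT20]. Quantum Kirwan surjectivity, a problem raised in [NWZ], was proved for toric orbifolds by González and Woodward [GW].

*Non-abelian $G$.* Webb [We] computed the small quasimap $I$-function, and Zhou [Zh] proved that it is a specialization $J(\mu)$ of the $J$-function. The strongest general result on twisted insertions that I know is the main theorem of Sultani and Webb [SW]. It gives an explicit specialization $J(\mu)$ with $\partial\mu/\partial t_i\equiv\gamma_i$, where the $\gamma_i$ are the *fundamental classes of the Weyl-invariant sectors*.

That theorem assumes in addition that (H) holds for a maximal torus and that stabilizer elements have connected centralizers. Its authors show that their method cannot reach the 3-cycle sector of $BS_3$. Further work on extended presentations [JSZ] concerns complete intersections in weighted projective stacks.

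*Semisimplicity.* Generic semisimplicity of big quantum cohomology is known for projective toric varieties and orbifolds [Ir07, GW] and, recently, for flag varieties [Flag]. It is also known for individual non-abelian quotients, such as the Kronecker moduli space in [Me].

### 1.2. The formula

Fix a maximal torus $T$, with Lie algebra $\mathfrak t$, cocharacter lattice $N\subset\mathfrak t$, Weyl group $W$, and a choice of positive roots. Put $S=\mathbb C[\mathfrak t]=H_T^*(\mathrm{pt})$. Let $\xi_1,\dots,\xi_n\in S$ be the weights of $V$, with corresponding coordinates $v_1,\dots,v_n$.

For $g\in T$, let $Z(g)$ be its centralizer, $W^g$ its stabilizer in $W$, and $V^{ss,g}=V^g\cap V^{ss}$. The inertia stack is the disjoint union of the sectors $\mathcal X_g=[V^{ss,g}/Z(g)]$, for $g\in T/W$. Fix $\ell\geq1$ such that $g^\ell=1$ whenever $\mathcal X_g\ne\emptyset$. There are restriction maps
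$$\mathrm{res}_g\colon S^{W^g}=H^*_{Z(g)}(\mathrm{pt})\to H^*(\mathcal X_g)\subset H.$$
Define
$$\Delta=\prod_{\alpha>0}\alpha,\qquad \Delta_g=\prod_{\alpha>0,\ \alpha(g)=1}\alpha,\qquad \pi_g(f)=\mathrm{res}_g\sum_{w\in W^g}w\Big(\frac f{\Delta_g}\Big)\quad(f\in S).$$
The sum is a polynomial, because $W^g$ contains the Weyl group of $Z(g)^\circ$. The map $\pi_g$ kills homogeneous polynomials of large degree. We extend it to power series, and linearly in $z^{\pm1}$.

For $\lambda\in N_{\mathbb Q}$, $h\in S[z]$ and $a\in\mathbb Q$, put
$$g_\lambda=\exp(-2\pi i\lambda),\qquad h^\lambda(x,z)=h(x+z\lambda,z),\qquad \epsilon(\lambda)=(-1)^{\sum_{\alpha>0}\lfloor\alpha(\lambda)\rfloor},$$
$$C(a,\xi)=\frac{\prod_{b\le0,\ b\in a+\mathbb Z}(\xi+bz)}{\prod_{b\le a,\ b\in a+\mathbb Z}(\xi+bz)}.$$
Denominators are expanded in $\xi/z$. For $h\in S[z]$ and $f\in S^W[z]$, set
$$\langle h\rangle=\sum_{\lambda\in N_{\mathbb Q}}\epsilon(\lambda)\,q^{\theta(\lambda)}\,\pi_{g_\lambda}\Big(h^\lambda\prod_iC(\xi_i(\lambda),\xi_i)\Big),\qquad I[f]=\frac{\langle f\Delta\rangle}{|W|}.\tag{1}$$
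We extend both expressions linearly in $z^{-1}$ and coefficientwise in formal variables.

Finally, if $\xi_i(\lambda)\ge0$ for all $i$ and $f\in S$, define
$$B_\lambda=\prod_i\prod_{k=0}^{\lceil\xi_i(\lambda)\rceil-1}(\xi_i-kz),\qquad P_{\lambda,f}=\frac{\epsilon(\lambda)}{\Delta}\sum_{w\in W}\mathrm{sgn}(w)\,w\big(f^{-\lambda}B_\lambda\big)\in S^W[z].\tag{2}$$

### 1.3. New results

Call the presentation *contracting* if $G$ has a central cocharacter $\zeta$ with $\xi_i(\zeta)>0$ for all $i$. Then $\mathcal X$ is proper. Conversely, every proper linear GIT quotient has a contracting presentation (Proposition 2.3). Conventions for $J$ are in §2.3.

**Theorem A.** *Suppose the presentation is contracting. Let $\phi_1,\dots,\phi_r$ be any basis of $H$ in which each element is supported on one sector. One can write $\phi_a=\pi_{g_{\lambda_a}}(f_a)$ with $f_a\in S$ and all $\xi_i(\lambda_a)\ge0$. Put*
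$$d_a=\theta(\lambda_a),\qquad \mathbb I=I\Big[\exp\Big(\frac1z\sum_at_aP_{\lambda_a,f_a}\Big)\Big],\qquad \mu=[z\mathbb I-z]_+.$$
*Then:*

1. *$\mathbb I=J(\mu)$.*
2. *$\partial\mu/\partial t_a$ is divisible by $q^{d_a}$, and $q^{-d_a}\partial\mu/\partial t_a\equiv\phi_a$ modulo $(q^{1/\ell},t)$.*
3. *The big $J$-function is obtained from $\mathbb I$ by a Birkhoff factorization and an invertible change of variables. Hence $\mathbb I$ determines all genus-zero descendant invariants, in every curve class.*

*For an arbitrary presentation satisfying* (H), *proper or not, this procedure applied to the presentation of Proposition 2.3 determines the full $J$-function of $\mathcal X$.*

Compared with [SW], Theorem A covers every class on every sector and drops the two additional hypotheses. The derivative condition acquires the monomial $q^{d_a}$, and part 3 shows that this loses no information.

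**Theorem B.** *For a contracting presentation, the linearized quantum Kirwan map from $H_G^*(V)=S^W$ to the orbifold quantum cohomology of $\mathcal X$ is a ring homomorphism. It is surjective once scalars are extended and $q$ is inverted.*

Here the map is defined through the $I$-function, and the precise statement is Theorem 4.2. We do not compare it with Woodward's construction by gauged maps [Wo].

**Theorem C.** *The big quantum cohomology of every proper linear GIT quotient is generically semisimple.*

This applies, for example, to all moduli spaces of representations of acyclic quivers for which semistability and stability coincide. By Teleman's theorem [Te], a semisimple homogeneous cohomological field theory with flat unit is determined by its genus-zero part. So for proper $\mathcal X$, the series $\mathbb I$ determines the Gromov–Witten theory in all genera.

**Sources of the method.** The series $I[e^{P/z}]$ is the big $I$-function of Ciocan-Fontanine and Kim [CK]. It was shown to lie on Givental's cone in the presence of good torus actions in [CK, CCK]. Closely related results are Pinharry's heavy–light wall-crossing [Pi] and Woodward's theory [Wo]. We derive the orbifold statement we need in §3, by reversing an argument of [CCIT09], and claim no priority for it.

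The $B_\lambda$ are the hypergeometric operators familiar from the toric case [Ir09, GW]. Antisymmetrization comes from the abelian/non-abelian correspondence [BCK], and Birkhoff factorization is used as in [CG]. The main new steps are Lemma 4.1, which shows that the untwisted insertions (2) produce every twisted class, and the argument of §5.

## 2. Preliminaries

### 2.1. The series $\langle h\rangle$

Let $\Sigma\subset N_{\mathbb R}$ be the union, over $v\in V^{ss}$, of the cones
$$\{\lambda:\xi_i(\lambda)\ge0\text{ whenever }v_i\ne0\}.$$
This is a finite union of rational polyhedral cones. By (H), semistable points are stable, so King's numerical criterion [Kin] gives
$$\theta>0\quad\text{on }\Sigma\setminus\{0\}.\tag{3}$$

**Lemma 2.1.**

(a) *The map $\pi_g\colon S\to H^*(\mathcal X_g)$ is surjective.*

(b) *Let $m_i\in\mathbb Z$, and suppose $\pi_{g_\lambda}\big(h\prod_iC(\xi_i(\lambda)-m_i,\xi_i)\big)\neq0$ for some $h$. Then there is $v\in V^{ss}$ such that $\xi_i(\lambda)-m_i\in\mathbb Z_{\ge0}$ whenever $v_i\ne0$.*

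*Proof.* (a) Assume $\mathcal X_g\neq\emptyset$. For $f\in S^{W^g}$ we have $\pi_g(f\Delta_g)=|W^g|\,\mathrm{res}_g(f)$. So it suffices to show that $\mathrm{res}_g$ is onto.

We claim that $V^{ss,g}$ is the semistable locus of $(V^g,Z(g)^\circ,\theta)$. A $G$-semistable point is clearly $Z(g)^\circ$-semistable. Conversely, let $v\in V^g$ be $G$-unstable. Apply Kempf's theorem [Ke] to the $g$-fixed point $(v,1)\in V\oplus\mathbb C_{\theta^{-\ell}}$ and the closed subset $V\times\{0\}$. It gives a parabolic subgroup containing $g$, each of whose maximal tori contains a destabilizing cocharacter. Since $g$ is semisimple, one of these tori contains $g$, and so lies in $Z(g)^\circ$. This proves the claim.

Kirwan surjectivity says that restriction from the equivariant cohomology of a representation to that of its semistable locus is onto ([Kir]; see [Ho] for the stratification in the affine setting). Apply it to $Z(g)^\circ$ and take invariants under $Z(g)/Z(g)^\circ$.

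(b) Put $g=g_\lambda$. By the localization formula, $\pi_g$ is the restriction $S\to H_T^*(V^{ss,g})$ followed by pushforward along the bundle with fibre $Z(g)/B$, for a Borel subgroup $B\subset Z(g)^\circ$.

The space $V^g$ is the sum of the weight spaces with $\xi_i(\lambda)\in\mathbb Z$. Let $\mathcal N=\{i:\xi_i(\lambda)-m_i\in\mathbb Z_{<0}\}$. The argument of $\pi_g$ is divisible by $\prod_{i\in\mathcal N}\xi_i$. If no $v$ as in the statement exists, then $(v_i)_{i\in\mathcal N}$ is a nowhere vanishing equivariant section, over $V^{ss,g}$, of a bundle with this Euler class. The argument therefore vanishes in $H_T^*(V^{ss,g})$. ∎

By (b) with $m_i=0$, only $\lambda\in\Sigma\cap\frac1\ell N$ contribute to (1). By (3), the sum lies in $H[z^{\pm1}][[q^{1/\ell}]]$, and $I[f]\equiv\mathrm{res}_1(f)$ modulo $q^{1/\ell}$.

**Lemma 2.2.** *We have*
$$\prod_{\alpha\text{ a root}}C(\alpha(\lambda),\alpha)^{-1}=\epsilon(\lambda)\frac{\Delta^\lambda}{\Delta_{g_\lambda}},\tag{4}$$
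$$\langle h\rangle=I\Big[\frac1\Delta\sum_{w\in W}\mathrm{sgn}(w)\,wh\Big].\tag{5}$$

*Proof.* Put $a=\alpha(\lambda)$. Cancelling factors shows that $C(a,\alpha)^{-1}C(-a,-\alpha)^{-1}$ equals $(-1)^{\lfloor a\rfloor}(\alpha+az)$ if $a\notin\mathbb Z$, and $(-1)^a(\alpha+az)/\alpha$ if $a\in\mathbb Z$. This gives (4).

The left side of (4) is $W$-equivariant in $\lambda$, and $w(h^\lambda)=(wh)^{w\lambda}$. Hence
$$w\big(\epsilon(\lambda)/\Delta_{g_\lambda}\big)=\mathrm{sgn}(w)\,\epsilon(w\lambda)/\Delta_{g_{w\lambda}}.$$
So the $w\lambda$-term of $\langle wh\rangle$ is $\mathrm{sgn}(w)$ times the $\lambda$-term of $\langle h\rangle$. This gives (5). ∎

Since $(\xi+az)C(a,\xi)=C(a-1,\xi)$, we also have, for all $\lambda'\in N_{\mathbb Q}$,
$$(B_\lambda)^{\lambda'}\prod_iC(\xi_i(\lambda'),\xi_i)=\prod_iC\big(\xi_i(\lambda')-\lceil\xi_i(\lambda)\rceil,\xi_i\big).\tag{6}$$

### 2.2. Reduction to contracting presentations

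Let $\bar G=G\times\mathbb C^*$ act on $\bar V=V\oplus\mathbb C$. Here $G$ acts trivially on the new coordinate $v_0$, and $\mathbb C^*$ acts on $\bar V$ by scalars. Let $\rho\colon\bar G\to\mathbb C^*$ be the projection.

**Proposition 2.3.** *For $m\gg0$, the presentation $(\bar V,\bar G,\theta\rho^m)$ satisfies* (H) *and is contracting. Its quotient $\bar{\mathcal X}$ contains $\mathcal X$ as the open substack $j\colon\{v_0\neq0\}\hookrightarrow\bar{\mathcal X}$, and equals $\mathcal X$ if $\mathcal X$ is proper. The map $j^*$ is surjective on Chen–Ruan cohomology, and $J^{\mathcal X}(j^*\mathbf t)$ is the part of $j^*J^{\bar{\mathcal X}}(\mathbf t)$ of $\rho$-degree zero.*

*Proof.* Choose finitely many generators of the algebra of semi-invariants on $V$ of weights $\theta^a$, $a\geq 0$. Take the $k$th to have weight $\theta^{a_k}$ and to be homogeneous of degree $e_k$, with $(a_k,e_k)\ne(0,0)$. Choose $m>e_k/a_k$ for all $k$ with $a_k>0$.

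The semi-invariants on $\bar V$ of weight $(\theta\rho^m)^a$ are spanned by the products $v_0^{ma-e}f$, where $f$ is a monomial in the generators of weight $\theta^a$ and degree $e\le ma$. Hence semistability of $(v,v_0)$ implies $v\in V^{ss}$, and the converse holds if $v_0\ne0$. This identifies $\{v_0\neq0\}$ with $\mathcal X$.

If $(v,0)$ is semistable, then some monomial with $e=ma>0$ is nonzero at $v$. Such a monomial must involve a generator with $a_k=0$. So at every semistable point, some homogeneous $G$-invariant polynomial on $\bar V$ of positive degree is nonzero. This has three consequences.

- Stabilizers have finite image in $\mathbb C^*$, so they are finite.
- The divisor $D=\{v_0=0\}$, whose class is $\rho$, is semiample.
- If $\mathcal X$ is proper, then $\mathbb C[V]^G=\mathbb C$ and $D$ is empty.

The new factor $\mathbb C^*$ is contracting. Surjectivity of $j^*$ follows from Lemma 2.1(a), since the classes $\mathrm{res}_g(f)$ extend to $\bar{\mathcal X}$. In particular $j_*$ is injective on curve classes.

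A connected curve of degree zero on the semiample divisor $D$ either lies in $D$ or misses it. So, in $\rho$-degree zero, the open substack $\mathrm{ev}_1^{-1}(I\mathcal X)$ of the stack of stable maps to $\bar{\mathcal X}$ is the stack of stable maps to $\mathcal X$. Virtual classes and proper pushforward commute with open restriction, which gives the last assertion. ∎

### 2.3. Results quoted from Gromov–Witten theory

Let $R=\mathbb C[[q^{1/\ell},t]]$, where $t$ is a finite set of variables, and let $\mathfrak m$ be its maximal ideal. Put $\mathcal H_+=H[z][[q^{1/\ell},t]]$. For $\mathbf t\in\mathfrak m\mathcal H_+$, set
$$J(\mathbf t)=\mathbf 1+\frac{\mathbf t(z)}z+\sum_{k,d,a}\frac{q^{\theta\cdot d}}{k!}\Big\langle\frac{\phi_a}{z(z-\psi)},\mathbf t(-\psi),\dots,\mathbf t(-\psi)\Big\rangle_{0,k+1,d}\phi^a,$$
where $\phi^a$ is the dual basis. For non-proper $\mathcal X$, the sum over $a$ is replaced by proper pushforward along $\mathrm{ev}_1$. This is the $J$-function of [SW], with the sign of $z$ changed in the argument $\mathbf t$.

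A series $F\equiv\mathbf 1\pmod{\mathfrak m}$ *lies on the cone* if $F=J([zF-z]_+)$, where $[\cdot]_+$ keeps the nonnegative powers of $z$.

We use the following facts. They also hold with *refined degrees*, meaning that the Novikov variables record the degree against every character of $G$. In (F2)–(F5), $\mathcal X$ is proper.

**(F1)** ([Zh, Theorem 1.12.2], in the normalization of [SW].) The small quasimap $I$-function lies on the cone, whether or not $\mathcal X$ is proper.

**(F2)** ([Gi, Ts].) For $\tau\in\mathfrak m\otimes H$, define $L_\tau\phi=z\partial_\phi J(\tau)$. Then $L_\tau=\mathrm{id}+O(1/z)$, $L_\tau\equiv\mathrm{id}\pmod{\mathfrak m}$, $L_\tau\mathbf 1=J(\tau)$, and $z\partial_\phi L_\tau=L_\tau\circ(\phi\,\star_\tau)$. Here $\star_\tau$ is the big quantum product.

**(F3)** ([Gi], [CCIT09, Appendix B].) The cone consists exactly of the series $L_\tau u$ with $\tau\in\mathfrak m\otimes H$ and $u\in\mathbf 1+\mathfrak m\mathcal H_+$. The pair $(\tau,u)$ is unique.

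**(F4)** (String and divisor equations.) Let $\chi$ be a character of $G$ and let $s_0,s_1$ be formal variables. Multiplying the degree $d$ term by $e^{(s_0+s_1\chi)/z+s_1\chi\cdot d}$, for all $d$, preserves the cone.

**(F5)** (Quantum Riemann–Roch [Ts]; see [CCIT09, Theorem 4.1] for this normalization and [To] for several bundles.) Put $\beta_k(x)=z^k\mathrm{Ber}_k(1+x/z)/k!$, where $\mathrm{Ber}_k$ is the Bernoulli polynomial. Thus
$$\beta_{k+1}(x)-\beta_{k+1}(x-z)=z\,x^k/k!,\qquad \beta_k(x)\equiv x^k/k!\pmod z.\tag{7}$$
Let $U_j$ be finitely many representations of $G$. Twist the virtual classes by $\exp\sum_{j}\sum_{k\ge1}s_{j,k}\,\mathrm{ch}_k(R\Gamma(U_j))$, where $R\Gamma(U_j)$ is the index complex of the associated bundle on the universal curve. Then $F$ lies on the twisted cone if and only if $\Psi F$ lies on the untwisted cone. Here $\Psi$ acts on $H^*(\mathcal X_g)$ by
$$\exp\Big(\frac1z\sum_{j,k}s_{j,k}\sum_{\eta\text{ weight of }U_j}\beta_{k+1}\big(\eta-\mathrm{age}_g(\eta)z\big)\Big),$$
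where $\eta(g)=e^{2\pi i\,\mathrm{age}_g(\eta)}$ and $0\le\mathrm{age}_g(\eta)<1$.

## 3. The big $I$-function lies on the cone

In this section we use refined degrees.

**Proposition 3.1.** *Under* (H), *the small quasimap $I$-function is $I[1]$.*

*Proof.* By (4), this is Webb's formula [We]. We recall the computation to show that, for a vector space, her two additional hypotheses are not needed.

Consider the $\mathbb C^*$-fixed quasimaps from $\mathbb P^1$, with an orbifold point allowed at $\infty$ and a base point allowed only at $0$. The $I$-function is the pushforward of their localization residue by evaluation at $\infty$, followed by the involution of $I\mathcal X$.

After a finite cover of $\mathbb C^*$, the $G$-bundle of such a quasimap is equivariant. On $\mathbb A^1\ni0$ it is therefore trivial, with action given by a cocharacter. The section is then $s\mapsto s^\lambda v$, where $\lambda\in N_{\mathbb Q}$ is unique up to $W$ and
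$$v\in V_\lambda\cap V^{ss},\qquad V_\lambda=\bigoplus_{\xi_i(\lambda)\in\mathbb Z_{\ge0}}\mathbb C_{\xi_i}.$$
Each such section extends uniquely to a representable map at $\infty$. After the involution, its value there is $(v,g_\lambda)$.

Isomorphisms between these sections are the gauge transformations $s^\lambda ps^{-\lambda}$ that are single-valued and regular at $0$. These $p$ form a connected group, since the centralizer of $\lambda$ is connected. It is the parabolic subgroup $Q_\lambda\subset Z(g_\lambda)^\circ$ whose roots satisfy $\alpha(\lambda)\in\mathbb Z_{\ge0}$. So the fixed components are
$$\mathcal F_\lambda=[(V_\lambda\cap V^{ss})/Q_\lambda],\qquad \lambda\in N_{\mathbb Q}/W.$$

The virtual tangent space is $R\Gamma(V)-R\Gamma(\mathfrak g)$. A weight $\xi$ with $\xi(\lambda)=a$ contributes Chern roots $\xi+bz$, with $b\in a+\mathbb Z$. They lie in $H^0$ for $0\le b\le a$ and in $H^1$ for $a<b<0$. The fixed part is therefore the tangent space of the smooth stack $\mathcal F_\lambda$. The inverse Euler class of the moving part is
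$$\prod_iC(\xi_i(\lambda),\xi_i)\prod_\alpha C(\alpha(\lambda),\alpha)^{-1}$$
with the factors having $b=0$ omitted.

Now push forward along $\mathcal F_\lambda\hookrightarrow[V^{ss,g_\lambda}/Q_\lambda]\to\mathcal X_{g_\lambda}$. The first map supplies the omitted factors $\xi_i$. The second supplies the omitted factors $1/\alpha$ and sums over $W^{g_\lambda}/\mathrm{Stab}_W(\lambda)$. By (4), the result is the contribution of the orbit $W\lambda$ to $I[1]$. ∎

**Proposition 3.2.** *Let $\mathcal X$ be proper, and let $P=\sum_at_aP_a$ be a finite sum with $P_a\in S^W[z]$. Then $I[e^{P/z}]$ lies on the cone.*

*Proof.* **Step 1: negative representations.** There are finitely many cocharacters $\nu_k\in N$ with $\theta(\nu_k)<0$ such that every unstable point of $V$ has a limit under a conjugate of some $\nu_k$. This follows from the numerical criterion, since only finitely many subspaces of $V$ occur as attracting sets of cocharacters of $T$.

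Call a representation $U$ *negative* if each of its weights $\eta$ satisfies $\eta(\nu_k)\ge0$ for all $k$ and $\eta\le0$ on $\Sigma$. The first condition gives $(V\oplus U)^{ss}=V^{ss}\times U$. Sums of negative representations are negative. By (3), for any $U$, the representation $U\otimes\theta^{-m}$ is negative for $m\gg0$.

**Step 2: a twisted mirror theorem.** Let $U=U_1\oplus\dots\oplus U_p$ be negative. Let $(\mathbb C^*)^p$ scale the summands, with equivariant parameters $\sigma_j$. Let $G\times(\mathbb C^*)^p$ act on $V\oplus U\oplus(\mathbb C^{m+1})^p$, with weight $-\sigma_j$ on the $j$th copy of $\mathbb C^{m+1}$, and use the stability character $\theta-\sum\sigma_j$.

Semi-invariants of positive weight are sums of products of a semi-invariant on $V\oplus U$ with forms of positive degree on each $\mathbb C^{m+1}$. So the semistable locus is $V^{ss}\times U\times(\mathbb C^{m+1}\setminus0)^p$. The quotient is the approximation over $(\mathbb P^m)^p$ to the Borel construction of $\mathcal Y=[(V^{ss}\times U)/G]$.

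Apply (F1) and Proposition 3.1 to this quotient. Degrees over $(\mathbb P^m)^p$ are nonnegative, so we may keep only the terms in which they vanish. Letting $m\to\infty$ gives the equivariant mirror theorem for $\mathcal Y$. By virtual localization [GP], the equivariant theory of $\mathcal Y$ is the theory of $\mathcal X$ twisted by the inverse equivariant Euler class of $U$. We therefore get a point of that twisted cone by inserting
$$\prod_j\prod_{\eta\text{ weight of }U_j}C(\eta(\lambda),\eta+\sigma_j)$$
inside $\pi_{g_\lambda}$ in the $\lambda$-term of $I[1]$. For $\lambda\in\Sigma$ this factor is a polynomial, so no choice of expansion is involved.

By Riemann–Roch, $R\Gamma(U_j)$ has rank $\operatorname{rk}U_j+\deg U_j-\sum\mathrm{age}(U_j)$, the sum being over the markings. Multiply each term by $\prod_j\sigma_j^{\deg U_j+\mathrm{age}(U_j)}$, according to its degree and sector. This converts the twisting by $1/(\sigma_j+c_1)$ into the twisting by $1/(1+y_jc_1)$, where $y_j=1/\sigma_j$. The latter is the twisting of (F5) with $s_{j,k}=(k-1)!\,(-y_j)^k$.

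Since $\eta(\lambda)+\mathrm{age}_{g_\lambda}(\eta)=\lceil\eta(\lambda)\rceil$, the inserted factor becomes
$$\prod_{j,\eta}\ \prod_{\substack{\eta(\lambda)<b\le0\\ b\in\eta(\lambda)+\mathbb Z}}\big(1+y_j(\eta+bz)\big).$$
By (7), this equals
$$\exp\frac1z\sum_{j,k,\eta}s_{j,k}\Big(\beta_{k+1}\big(\eta+\eta(\lambda)z\big)-\beta_{k+1}\big(\eta-\mathrm{age}_{g_\lambda}(\eta)z\big)\Big).$$
The operator $\Psi$ cancels the second term. Put $p_{U,k}=\sum_\eta\beta_k(\eta)\in S^W[z]$, the sum being over the weights of $U$. We conclude that
$$F(s)=I\Big[\exp\Big(\frac1z\sum_j\sum_{k\ge1}s_{j,k}\,p_{U_j,k+1}\Big)\Big]$$
lies on the untwisted cone when $s_{j,k}=(k-1)!\,(-y_j)^k$.

**Step 3: independent parameters.** Regard $F-J([zF-z]_+)$ as a power series in independent variables $s_{j,k}$, with $s_{j,k}$ of weight $k$. Apply Step 2 with each $U_j$ repeated $M$ times. It shows that this series vanishes under the substitution
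$$s_{j,k}=(k-1)!\sum_{l=1}^M(-y_{j,l})^k.$$
The first $M$ power sums in $M$ variables are algebraically independent, so the terms of weight at most $M$ vanish. As $M$ is arbitrary, $F(s)$ lies on the cone.

**Step 4: arbitrary $P$.** Modulo $z$ we have $p_{U,k}=\mathrm{ch}_k(U)$. As $U$ runs over all representations, these classes span the degree $k$ part of $S^W$. Negative representations suffice, because $\mathrm{ch}_k(U\otimes\theta^{-m})$ is a polynomial in $m$.

So $S^W[z]$ has a homogeneous $\mathbb C[z]$-basis $\{p_i\}$ consisting of $1$, characters of $G$, and elements $p_{U,k}$ with $U$ negative and $k\ge2$. By Step 3 and (F4), $I[\exp(\sum s_ip_i/z)]$ lies on the cone for any finite set of variables $s_i$.

Write $P=P'+zP''$, where $P'=\sum s_ip_i$ with each $s_i$ linear in $t$, and $P''\in\sum_a t_aS^W[z]$. By (F3), $I[e^{P'/z}]=L_\tau u$. Differentiating in $s_i$ before specializing, and using (F2), gives
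$$I[p_ie^{P'/z}]=L_\tau(\partial_i\tau\star_\tau u+z\partial_iu)\in L_\tau\mathcal H_+.$$
Expanding $e^{P''}-1$ in the basis $\{p_i\}$, we get $I[e^{P/z}]\in L_\tau(\mathbf 1+\mathfrak m\mathcal H_+)$. This lies on the cone by (F3). ∎

## 4. Proofs of Theorems A and B

From now on the presentation is contracting.

**Lemma 4.1.** *Suppose $\mathcal X_{g_\lambda}\neq\emptyset$ and $\xi_i(\lambda)\ge0$ for all $i$. For $f\in S$ and $h\in S^W[z]$,*
$$I[P_{\lambda,f}\,h]=q^{\theta(\lambda)}\Big(\pi_{g_\lambda}(f\,h^\lambda)+O(q^{1/\ell})\Big).$$

*Proof.* By (5), the left side is $\epsilon(\lambda)\langle f^{-\lambda}B_\lambda h\rangle$. By (6), its term indexed by $\lambda'$ is
$$\epsilon(\lambda)\epsilon(\lambda')\,q^{\theta(\lambda')}\,\pi_{g_{\lambda'}}\Big(f^{\lambda'-\lambda}h^{\lambda'}\prod_iC\big(\xi_i(\lambda')-\lceil\xi_i(\lambda)\rceil,\xi_i\big)\Big).$$
Suppose this is nonzero. Lemma 2.1(b) gives $v\in V^{ss}$ with $\xi_i(\lambda')\ge\lceil\xi_i(\lambda)\rceil\ge\xi_i(\lambda)$ whenever $v_i\neq0$. Hence $\lambda'-\lambda\in\Sigma$. By (3), either $\theta(\lambda')>\theta(\lambda)$ or $\lambda'=\lambda$.

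When $\lambda'=\lambda$, every factor $C(a,\xi_i)$ has $-1<a\le0$, and so equals $1$. ∎

**Proof of Theorem A.** Each sector has the form $\mathcal X_{g_\lambda}$. Adding a large integer multiple of $\zeta$ to $\lambda$ makes all $\xi_i(\lambda)\ge0$ without changing $g_\lambda$. The $f_a$ exist by Lemma 2.1(a).

Part 1 is Proposition 3.2. Put $P=\sum t_aP_{\lambda_a,f_a}$. Lemma 4.1, applied to the coefficients of $e^{P/z}$, shows that
$$M\phi_a:=q^{-d_a}z\,\partial_{t_a}\mathbb I=q^{-d_a}I[P_{\lambda_a,f_a}e^{P/z}]$$
has no negative powers of $q$ and is congruent to $\phi_a$ modulo $\mathfrak m$. Taking $[\cdot]_+$ proves part 2.

For part 3, note that the explicit matrix $M$ is the identity modulo $\mathfrak m$. It therefore has a unique factorization $M=M_-M_+$ in which both factors are the identity modulo $\mathfrak m$, $M_-=\mathrm{id}+O(1/z)$, and $M_+$ has no negative powers of $z$. The factors are computed order by order in $\mathfrak m$, by separating negative and nonnegative powers of $z$.

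Write $\mathbb I=L_\tau u$ as in (F3), with $\tau=\tau(t)$. By (F2),
$$L_\tau^{-1}M\phi_a=q^{-d_a}\big(\partial_a\tau\star_\tau u+z\partial_au\big).\tag{8}$$
The right side has no negative powers of $z$, so $M_-=L_\tau$. Thus
$$M_-\mathbf 1=J(\tau(t))=\mathbf 1+\tau(t)/z+O(z^{-2}),$$
which also determines $\tau(t)$.

Set $z=0$ in (8). Since $u|_{z=0}\equiv\mathbf 1$ is a unit for $\star_\tau$, we get $q^{-d_a}\partial_a\tau\equiv\phi_a\pmod{\mathfrak m}$. So $t\mapsto\tau'=\tau(t)-\tau(0)$ is an invertible formal change of variables over the field $K=\mathbb C((q^{1/\ell}))$.

Inverting it computes $J(\tau(0)+\tau')$ as a power series in $\tau'$. By the definition of $J$, this series has no negative powers of $q$. As $\tau(0)$ is divisible by $q^{1/\ell}$, we may substitute $\tau'\mapsto\tau'-\tau(0)$. This gives $J(\tau')$ for a general point $\tau'$ of $H$.

Only finitely many effective curve classes have a given $\theta$-degree. The divisor equation separates them, by linear independence of exponentials. By (F2) and (F3), the big $J$-function determines the cone, and hence all genus-zero descendant invariants.

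The final assertion of the theorem follows from Proposition 2.3. ∎

Now let $P=\sum t_aP_a$ be any finite sum with $P_a\in S^W[z]$, possibly empty. Write $I[e^{P/z}]=L_{\tau(P)}u(P)$. The *linearized quantum Kirwan map* at $P$ is
$$\kappa(f)=\frac{d}{ds}\Big|_{s=0}\tau(P+sf),\qquad f\in S^W.$$

**Theorem 4.2 (Theorem B).** *The map $\kappa\colon S^W\otimes R\to(H\otimes R,\star_{\tau(P)})$ is a homomorphism of $R$-algebras. Modulo $\mathfrak m$ it is the classical Kirwan map $\mathrm{res}_1$. Its image contains $q^{\max d_a}H\otimes R$.*

*Proof.* Write $\tau=\tau(P)$ and $u_0=u(P)|_{z=0}$. The element $u_0$ is a unit. Apply $z\partial_s$ to $I[e^{(P+sf)/z}]$ and use (F2). By linearity in $z$, for all $f\in S^W[z]$ we obtain
$$L_\tau^{-1}I[fe^{P/z}]\in\kappa(f|_{z=0})\star_\tau u_0+z\mathcal H_+.\tag{9}$$
This shows that $\kappa(1)=\mathbf 1$ and $\kappa\equiv\mathrm{res}_1\pmod{\mathfrak m}$.

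For $f,f'\in S^W$, applying $z\partial_s\,z\partial_{s'}$ to $I[e^{(P+sf+s'f')/z}]$ gives
$$L_\tau^{-1}I[ff'e^{P/z}]\in\kappa(f)\star_\tau\kappa(f')\star_\tau u_0+z\mathcal H_+.$$
Comparison with (9) gives $\kappa(ff')=\kappa(f)\star_\tau\kappa(f')$.

Finally, by (9) and Lemma 4.1, the elements $q^{-d_a}\kappa(P_{\lambda_a,f_a}|_{z=0})$ lie in $H\otimes R$ and are congruent to $\phi_a$ modulo $\mathfrak m$. They therefore form a basis of $H\otimes R$. ∎

## 5. Proof of Theorem C

By Proposition 2.3 we may assume the presentation is contracting. We first show that the spectrum of quantum cohomology is covered by critical points of a $W$-invariant potential on $\mathfrak t$. We then show that these points are nondegenerate for generic $P$, including those on root hyperplanes.

Let $\{P_a\}$ be a basis of the invariant polynomials of degree less than $3|W|$, and put $P=\sum t_aP_a$. We use the following property.

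**(∗)** *For every field $E\supset\mathbb C$ and every $x\in\mathfrak t\otimes E$ with stabilizer $W_x$, each $W_x$-invariant 2-jet at $x$ is the jet of an $E$-linear combination of the $P_a$.*

To see this, transport the jet along the orbit $Wx$. Polynomials of degree at most $3k-1$ interpolate arbitrary 2-jets at $k$ points. Interpolate, and then average over $W$.

**Step 1: relations.** Let $N^+=\{\nu\in N:\xi_i(\nu)\ge0\text{ for all }i\}$. This set is $W$-stable. It spans $\mathfrak t$, because all $\xi_i(\zeta)$ are positive. For $\nu\in N^+$, put
$$\Phi_\nu=e^{-\partial_\nu P}\prod_i\xi_i^{\,\xi_i(\nu)}-\epsilon(\nu)q^{\theta(\nu)}\in S[q][[t]].$$
Then $w\Phi_\nu=\Phi_{w\nu}$. Extend $\kappa$ by $t$-adic continuity. We claim that
$$\kappa\Big(\sum_{w\in W}w(f\Phi_\nu)\Big)=0\qquad\text{for all }f\in S.\tag{10}$$

We have $g_{\lambda+\nu}=g_\lambda$ and $\epsilon(\lambda+\nu)=\epsilon(\lambda)\epsilon(\nu)$. So (6) and a shift of the summation index in (1) give
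$$\langle h^{-\nu}B_\nu\rangle=\epsilon(\nu)q^{\theta(\nu)}\langle h\rangle.$$
Taking $h=f\Delta e^{P/z}$, we get $\langle h'e^{P/z}\rangle=0$, where
$$h'=(f\Delta)^{-\nu}B_\nu\,e^{(P^{-\nu}-P)/z}-\epsilon(\nu)q^{\theta(\nu)}f\Delta\in S[z,q][[t]].$$
Here $h'|_{z=0}=f\Delta\Phi_\nu$. Equations (5) and (9) now give (10).

**Step 2: a finite algebra.** Let $\mathcal O=K[[t]]$, with fraction field $\mathcal K$. Put
$$A=(H\otimes\mathcal O,\star_{\tau(P)}),\qquad \hat S=(S\otimes K)[[t]].$$
By Theorem 4.2, $\kappa$ extends to a surjection $\hat S^W\to A$. Let $\mathfrak k$ be its kernel, and let $\mathfrak j\subset\hat S$ be the ideal generated by the $\Phi_\nu$. Put
$$\tilde A=\hat S/(\mathfrak j+\mathfrak k\hat S).$$
Averaging over $W$ and using (10) shows that $(\mathfrak j+\mathfrak k\hat S)^W=\mathfrak k$. So $A$ embeds in $\tilde A$.

Since $S$ is finite over $S^W$, the algebra $\tilde A$ is finite over $\mathcal O$. By Nakayama's lemma it is generated, as an $\mathcal O$-algebra, by the linear functions on $\mathfrak t$. We will show that the Artinian algebra $\tilde A\otimes_{\mathcal O}\mathcal K$ is reduced.

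Let $E$ be one of its residue fields, a finite extension of $\mathcal K$. Let $x\in\mathfrak t\otimes E$ be the corresponding point. The relation $\Phi_\zeta=0$ shows that $\xi_i(x)\neq0$ for all $i$. Define a symmetric bilinear form on $\mathfrak t\otimes E$ by
$$\mathsf H=\sum_i\frac{\xi_i\otimes\xi_i}{\xi_i(x)}-\sum_at_a\,d^2P_a|_x.$$

Let $\delta\colon\tilde A\to E$ be a $K$-linear derivation whose image lies in a finitely generated $\mathcal O$-module. We may take this module to be an $\tilde A$-submodule $\mathcal M\subset E$. Then $\delta((t)^{k+1}\tilde A)\subset(t)^k\mathcal M$, and $\bigcap_k(t)^k\mathcal M=0$. So $\delta$ differentiates the series $e^{-\partial_\nu P}$ term by term.

Take logarithmic derivatives of the relations $\Phi_\nu=0$. Since $N^+$ spans $\mathfrak t$, we obtain
$$\mathsf H(\delta x,\,\cdot\,)=\sum_a\delta(t_a)\,dP_a|_x.\tag{11}$$
Because $\tilde A$ is finite over $\mathcal O$, this applies to every $\mathcal O$-linear derivation. It also applies to the composite of $\tilde A\to E$ with $\partial_a$, the unique extension of $\partial/\partial t_a$ to $E$.

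**Step 3: $\mathsf H$ is nondegenerate.** The group $W_x$ is the pointwise stabilizer of a subspace of $N_{\mathbb Q}$, so it is generated by reflections. Write
$$\mathfrak t=\mathfrak t_0\oplus\mathfrak t_1\oplus\dots\oplus\mathfrak t_p,$$
where $\mathfrak t_0=\mathfrak t^{W_x}$ and the other summands are the reflection representations of the irreducible factors of $W_x$. These are nontrivial, absolutely irreducible, self-dual and pairwise non-isomorphic.

Fix a $W$-invariant inner product $\omega$ on $N_{\mathbb R}$. The form $\mathsf H$ is $W_x$-invariant. By Schur's lemma the decomposition is $\mathsf H$-orthogonal, and $\mathsf H=\gamma_j\omega$ on $\mathfrak t_j$ for $j\ge1$, with $\gamma_j\in E$.

Since $x\in\mathfrak t_0\otimes E$, we have $\partial_ax\in\mathfrak t_0\otimes E$. By (11), $\mathsf H(\partial_ax,\cdot)=dP_a|_x$. By (∗), these covectors span $\mathfrak t_0^*\otimes E$. Hence $\mathsf H$ is nondegenerate on $\mathfrak t_0\otimes E$.

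Use (∗) again to choose $c_a\in E$ with
$$\sum c_a\,dP_a|_x=0,\qquad \sum c_a\,d^2P_a|_x=\omega.$$
Let $\delta=\sum c_a\partial_a$, a derivation of $E$. Then $\delta x\in\mathfrak t_0\otimes E$ and $\mathsf H(\delta x,\cdot)=0$, so $\delta x=0$. Applying $\delta$ to the definition of $\mathsf H$ now gives $\delta\mathsf H=-\omega$. Thus $\delta\gamma_j=-1$, and in particular $\gamma_j\ne0$. So $\mathsf H$ is nondegenerate.

**Step 4: conclusion.** By (11) and Step 3, every $\mathcal K$-linear derivation $\tilde A\otimes\mathcal K\to E$ kills $x$, and is therefore zero. We are in characteristic zero, so the local factor with residue field $E$ has zero cotangent space and is a field.

Hence $\tilde A\otimes\mathcal K$ is reduced, and so is its subalgebra $A\otimes\mathcal K$. The discriminant of the trace form of $\star_\tau$ is therefore nonzero after the specialization $\tau=\tau(P)$. So it is a nonzero power series in $\tau$ and the Novikov variables, which is generic semisimplicity. ∎

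## 6. Two sectors not reached in [SW]

In both examples $\mathfrak t$ has coordinates $x_1,x_2$, with $\Delta=x_1-x_2$, $\theta=x_1+x_2$ and $\zeta=(1,1)$.

**The stack $BS_3$.** The presentation by binary cubics in [SW] has weights $2x_2-x_1,\ x_2,\ x_1,\ 2x_1-x_2$. The 3-cycle sector corresponds to $\lambda=(\frac23,\frac13)$. We find $B_\lambda=x_1x_2(2x_1-x_2)$, so
$$P_{\lambda,1}=3x_1x_2,\qquad I[3x_1x_2]=q\,\mathbf 1_{(123)}+O(q^{3/2}).$$
As a check, the coefficient of $q\,\mathbf 1_{(123)}$ in the small $I$-function is computed in [SW] to be $3/(2z^2)$. Inserting $3x_1x_2$ multiplies it by $3\cdot\frac{2z}3\cdot\frac z3$, which gives $1$.

**The weighted Grassmannian $wGr(2,5)$.** The weights are $x_1$ and $x_2$, three times each, and $2x_1+x_2$ and $x_1+2x_2$, twice each. The sector of $(-1,1)\in T$ is not Weyl-invariant. For $\lambda=(\frac12,0)$ we get
$$P_{\lambda,1}=(x_1^2+x_1x_2+x_2^2)(2x_1+x_2)^2(x_1+2x_2)^2,$$
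and $I[P_{\lambda,1}]=q^{1/2}\,\mathbf 1_{(-1,1)}$ plus terms of higher order in $q$.
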